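\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\nk}{\mathfrak n}
\newcommand{\Nk}{\mathfrak N}
\newcommand{\mk}{\mathfrak m}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\Kb}{\overline K}
\newcommand{\SP}{\textsf{SP}}
\newcommand{\FP}{\textsf{FP}}
\newcommand{\EP}{\textsf{EP}}
\newcommand{\CP}{\textsf{CP}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
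\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Numerosities of definable sets and pseudofinite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03C60, 12L12; secondary 03C20, 11G20, 12E30.}

\begin{abstract}
We study ``numerosities'' for the sets of tuples definable in a field. These are additive notions of size that respect finite covers and obey a weak form of Euclid's principle. We prove that an infinite field has a numerosity \emph{if and only if it is pseudofinite}. In particular, every infinite field definable in a measurable structure is pseudofinite, which answers a question of Macpherson and Steinhorn. The same holds for infinite fields with a partially ordered strong Euler characteristic. It also follows that the theory of finite fields is axiomatized, over the theory of fields, by a single pigeonhole scheme. The proof passes from numerosities to a ring with a positive cone, and then studies the \emph{characteristic series} of the set of effective divisors of a curve.
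\end{abstract}

\maketitle

\section*{Introduction}

This paper determines the fields in which definable sets can be counted according to the rules that hold for finite sets. The obvious examples are the \emph{pseudofinite} fields, \emph{i.e.} the infinite models of the theory of finite fields. By a theorem of Ax \cite{ax}, these are exactly the fields that are perfect, have absolute Galois group $\widehat\Z$, and are \emph{pseudo algebraically closed} (PAC): every geometrically irreducible variety has a rational point. A field with the first two properties is called \emph{quasi-finite}.

The converse problem has been raised in two settings. Kraj\'\i\v cek and Scanlon \cite{ks} asked which fields have a partially ordered strong Euler characteristic, and Scanlon \cite{sc} showed that infinite fields with an ordered one are quasi-finite. Macpherson and Steinhorn \cite{ms} introduced \emph{measurable structures}, whose definable sets have a dimension and a measure like those found in \cite{cdm} for finite fields. They recorded that Scanlon's argument applies to infinite measurable fields, and asked whether these fields are pseudofinite (see also \cite{em}). In both settings the missing property is PAC.

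Measurable fields are supersimple, so the latter question is a case of the conjecture that infinite supersimple fields are PAC. The closest results known to us come from work on that conjecture. They give the triviality of the Brauer group \cite{psw}, points on elliptic and hyperelliptic curves with generic moduli \cite{mp}, and points on all elliptic curves when the field has exactly one quadratic extension \cite{mw}. To our knowledge, arbitrary curves have not been treated in either setting.

Here we obtain points on \emph{all} curves, from a hypothesis weaker than both of those above. We assume no dimension theory, no definability of sizes, and no Fubini property for infinite fibres. The terminology is suggested by the work of Forti and Morana Roccasalvo \cite{fm} on sets of tuples of natural numbers. They replace a set by its \emph{characteristic series}, and describe numerosities by means of ideals that avoid the positive series and have a totally ordered quotient. Two steps of our proof resemble this pattern. First, a ring with a positive cone turns any numerosity into a real valued ``density''. Then the density turns the effective divisors of a curve into a power series, and positivity forces this series to be $1/(1-u)$.

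The series in question is a normalized zeta function, and several of our tools are classical. Its rationality is proved by F.~K.~Schmidt's method, which Kapranov \cite{ka} extended to general Euler characteristics. The reduction to cyclic covers is Artin's, and twisted sets of points are used as in Bombieri \cite{bo}. The usual proofs of the Weil estimate are not available, since there is no Frobenius endomorphism. In their place we compare a cover of the line with infinitely many of its \emph{translates}. This step (Lemma \ref{vanish}) is the main new ingredient. It is in the spirit of Davenport's elementary estimates of character sums \cite{da}, and of the Landau--Page principle that exceptional characters repel each other.

\medskip
Section \ref{num} introduces numerosities, states the main theorem, and constructs densities. Section \ref{ser} deals with characteristic series of curves. In Section \ref{pts} we show that every curve has density one, which completes the proof. Section \ref{fin} collects some consequences and questions.

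\medskip
Our references are \cite{fj} for field arithmetic, and \cite{se,st} for curves and their abelian covers.

\section{Numerosities of definable sets}\label{num}

Throughout, $K$ is an infinite field, and \emph{definable} means definable with parameters in the language of rings. Finite disjoint unions of definable sets are coded as definable sets in the usual way, and $kX$ is the disjoint union of $k$ copies of $X$. For $k\ge1$, a map is \emph{$k$-to-$1$} if every point of its target has exactly $k$ preimages.

A notion of size should be additive, and should respect finite covers. As for the principle that the whole is greater than the part, we require it only when the part is a proper fraction of the whole. This allows for notions of size that neglect sets of lower dimension.

\begin{definition}\label{numdef}
A \emph{numerosity} on $K$ is a map $\nk$ from the definable sets into a partially ordered commutative monoid $(\Nk,+,0,\le)$, with $0=\nk(\emptyset)\le\nk(X)$ for all $X$, that satisfies the following principles.
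\begin{description}
\item[\SP\ (Sum Principle)] If $X,Y\subseteq K^n$ are disjoint, then $\nk(X\cup Y)=\nk(X)+\nk(Y)$.
\item[\FP\ (Fibre Principle)] If there is a definable $k$-to-$1$ map $X\to Y$, then $\nk(X)=k\,\nk(Y)$.
\item[\EP\ (Euclidean Principle)] If $X\neq\emptyset$ and $k>l\ge0$, then $k\,\nk(X)\not\le l\,\nk(X)$.
\end{description}
\end{definition}

\begin{remark}\label{examples}
Each of the following restricts to a numerosity on any infinite field definable in the given structure.

\smallskip\noindent
$\bullet$ A \emph{measurable structure} \cite{ms} assigns to each nonempty definable set a pair $h(X)=(\dim X,\operatorname{meas}X)\in\N\times\R_{>0}$, with $h(X)=(0,|X|)$ for finite $X$, and $h(\emptyset)=(0,0)$. Order the pairs lexicographically. Add two pairs by adding the measures if the dimensions agree, and by taking the larger pair otherwise. Then \SP\ and \FP\ are instances of the Fubini axiom for $h$, and \EP\ holds because measures are positive.

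\smallskip\noindent
$\bullet$ A \emph{partially ordered strong Euler characteristic} \cite{ks} is an additive and multiplicative invariant $\chi\ge0$ of definable sets, with values in a partially ordered ring where $0<1$. It gives singletons the value $1$, and satisfies $\chi(X)=c\,\chi(Y)$ whenever all fibres of a definable map $X\to Y$ have characteristic $c$. Here \EP\ holds because $\chi(X)\ge1$ for nonempty $X$.

\smallskip\noindent
$\bullet$ A \emph{generalised measurable structure} \cite{amsw} has an additive measuring function with the Fubini property. Its values lie in a totally ordered semiring in which $(l+1)s>ls$ for all $s>0$.
\end{remark}

The only consequence of Definition \ref{numdef} that we shall need does not mention sizes at all.

\begin{description}
\item[\CP\ (Counting Principle)] Let $f,g:Z\to K^d$ be definable maps. If $f$ is $k$-to-$1$ and every fibre of $g$ has at most $l$ points, then $k\le l$.
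\end{description}

\begin{theorem}\label{main}
The following are equivalent for an infinite field $K$:
\begin{enumerate}
\item $K$ is pseudofinite;
\item $K$ has a numerosity;
\item $K$ satisfies \CP.
\end{enumerate}
\end{theorem}

\begin{cor}\label{answers}
An infinite field is pseudofinite whenever it is definable in a measurable structure, in a generalised measurable structure, or in a structure with a partially ordered strong Euler characteristic.
\end{cor}

Two implications of the theorem are immediate. A pseudofinite field embeds elementarily into an ultraproduct of finite fields, and the nonstandard number of elements is then a numerosity. So (1) implies (2). Next, given a numerosity and $f,g$ as in \CP, let $Y_j$ be the set of points having exactly $j$ preimages under $g$. Then
$$k\,\nk(K^d)=\nk(Z)=\sum_{j=0}^{l}j\,\nk(Y_j)\le l\,\nk(K^d),$$
and $k\le l$ by \EP. So (2) implies (3).

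The rest of the proof begins with the passage from \CP\ to real numbers. Say that a definable set has \emph{rank at most $d$} if it admits a definable map into $K^d$ whose fibres have bounded finite size. By Noether normalization, the $K$-points of an algebraic set of dimension at most $d$ form a set of rank at most $d$.

\begin{definition}\label{dens}
A \emph{density} on $K$ is a sequence of functions $\nu_d$, $d\ge0$, where $\nu_d$ assigns a non-negative real number to each definable set of rank at most $d$, such that:
\begin{enumerate}
\item[(D1)] $\nu_d$ is additive on disjoint unions;
\item[(D2)] $\nu_d(X)=k\,\nu_d(Y)$ if $Y$ has rank at most $d$ and there is a definable $k$-to-$1$ map $X\to Y$;
\item[(D3)] $\nu_{d+e}(X\times Y)=\nu_d(X)\,\nu_e(Y)$ if $X,Y$ have ranks at most $d,e$;
\item[(D4)] $\nu_d(K^d)=1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{exist}
If $K$ satisfies \CP, then $K$ has a density.
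\end{proposition}

\begin{proof}
Call $X$ and $Y$ \emph{equinumerous}, written $X\approx Y$, if for some $k$ there is a definable set with definable $k$-to-$1$ maps to both $X$ and $Y$. This relation is transitive, by taking fibre products, and it is compatible with Cartesian products. It is also compatible with disjoint unions, since $k$ can be replaced by any of its multiples. So the classes $[X]$ form a commutative semiring. If $X\to Y$ is definable and $k$-to-$1$, then the set $kX$ witnesses that $[X]=k[Y]$.

Invert $q=[K]$ in this semiring, and let $\mathcal B$ be the subsemiring of all fractions $[X]/q^d$ with $X$ of rank at most $d$. Suppose that $X\to K^d$ has fibres of size at most $c$, and let $Y_j$ be the set of points with exactly $j$ preimages. Then $[X]+\sum_j(c-j)[Y_j]=c\,q^d$. Hence
\begin{equation}\label{compl}
\text{for every } s\in\mathcal B \text{ there are } s'\in\mathcal B \text{ and an integer } c\ge1 \text{ with } s+s'=c.
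\end{equation}
Let $\RR$ be the ring of differences of $\mathcal B$, and let $\RR^+$ be the image of $\mathcal B$ in $\RR$.

\begin{claim}
$-1\notin\RR^+$.
\end{claim}

Otherwise $s+1+w=s$ for some $s,w\in\mathcal B$, and \eqref{compl} gives $c+1+w=c$. Clearing denominators, we get $(c+1)K^d\sqcup W\approx cK^d$ for some $d$ and $W$. Take a set with $k$-to-$1$ maps to both sides, and let $Z$ be the preimage of $(c+1)K^d$. Then $Z$ has a $(c+1)k$-to-$1$ map to $K^d$, and another map to $K^d$ with fibres of size at most $ck$. This contradicts \CP\ and proves the claim.

\smallskip
It follows that there is a ring homomorphism $\Phi:\RR\to\R$ that is non-negative on $\RR^+$. This is a theorem of Krivine \cite{kr}, whose short proof we recall. By \eqref{compl}, every element of $\RR$ lies between two integers in the preorder given by $\RR^+$. By the claim, no negative integer is in $\RR^+$. So the Hahn--Banach theorem provides an additive map $\Phi:\RR\to\R$ that is non-negative on $\RR^+$ and has $\Phi(1)=1$. These maps form a compact convex set, and we take an extreme point $\Phi$ of it. If $s+s'=c$ with $s,s'\in\RR^+$, then $c\,\Phi$ is the sum of the maps $x\mapsto\Phi(sx)$ and $x\mapsto\Phi(s'x)$. Both are additive and non-negative on $\RR^+$, so both are multiples of $\Phi$. Thus $\Phi(sx)=\Phi(s)\Phi(x)$, and $\Phi$ is multiplicative.

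Now $\nu_d(X)=\Phi([X]/q^d)$ is a density.
\end{proof}

The kernel of $\Phi$ plays the role that gauge ideals have in \cite{fm}, except that it also absorbs the infinitesimal sizes.

\medskip
\emph{From now on a density on $K$ is fixed.} Since $K$ is infinite, $\nu_1$ vanishes on singletons. So, by (D3), $\nu_d$ vanishes on all sets of rank at most $d-1$.

Call $F:X\to\C$ \emph{simple} if it takes finitely many values, each on a definable set. For $X$ of rank at most $d$ put $\int_XF\,d\nu_d=\sum_z z\,\nu_d(F^{-1}(z))$. This integral is linear and positive, and by (D3) it is multiplicative on products. If $Y$ has rank at most $d$ and $p:X\to Y$ is definable with fibres of bounded size, then
\begin{equation}\label{push}
\int_XF\,d\nu_d=\int_Y\Big(\sum_{p(x)=y}F(x)\Big)\,d\nu_d(y).
\end{equation}
Indeed, for an indicator function this follows from (D2), after splitting $Y$ according to the value of the inner sum.

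The next proposition is due to Scanlon \cite{sc}. We include his argument because our hypothesis is different.

\begin{proposition}\label{qf}
$K$ is quasi-finite.
\end{proposition}

\begin{proof}
If $K$ has characteristic $p$ and $c\in K$ is not a $p$-th power, then $(x,y)\mapsto x^p+cy^p$ is injective. So $K^2$ has rank at most $1$, against (D4). Hence $K$ is perfect.

Identify $K^n$ with the set of monic polynomials of degree $n$. Let $I_n$ be the subset of the irreducible ones, and put $b_n=\nu_n(I_n)$. The polynomials of degree $m$ that are not squarefree lie in a hypersurface, so they have density $0$. A squarefree one with $m_n$ irreducible factors of degree $n$, for each $n$, has $\prod m_n!$ preimages under the multiplication map $\prod I_n^{m_n}\to K^m$. So \eqref{push} gives
$$1=\sum_{m_1+2m_2+\dots=m}\ \prod_n\frac{b_n^{m_n}}{m_n!}\qquad\text{for all } m.$$
In other words $\exp(\sum b_nu^n)=1/(1-u)$, and $b_n=1/n$.

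In particular $K$ has an extension $L$ of degree $n$. The elements that do not generate $L$ lie in finitely many proper subspaces, so the generators have density $1$. Their minimal polynomials therefore form a subset of $I_n$ of density $1/|\Aut(L/K)|\ge1/n$. Non-isomorphic extensions give disjoint subsets. Hence $L$ is Galois and is the only extension of degree $n$. A finite group with at most one subgroup of each index is cyclic, so the absolute Galois group of $K$ is $\widehat\Z$.
\end{proof}

Let $K_n$ be the extension of degree $n$ in an algebraic closure $\Kb$, and fix a topological generator $\sigma$ of the Galois group. We identify $K_n$ with $K^n$ by means of a basis. The field operations of $K_n$ and the action of $\sigma$ on it are then definable in $K$.

\begin{remark}\label{base}
The functions $\nu_{rd}$, $d\ge0$, restrict to a density on the field $K_r$. So everything that we prove for $K$, $\sigma$, $\nu_d$ applies also to $K_r$, $\sigma^r$, $\nu_{rd}$.
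\end{remark}

\section{The characteristic series of a curve}\label{ser}

By a \emph{curve} we mean a smooth, affine, geometrically irreducible curve $Y$ over $K$. We denote by $\overline Y$ its smooth completion, and by $g(Y)$ the genus of $\overline Y$. The set $Y(K_n)$ has a definable map into $K_n$ with fibres of bounded size, so it has rank at most $n$.

\smallskip\noindent
$\bullet$ $\Div(Y)$ is the group of all $\sigma$-invariant divisors supported on $Y(\Kb)$. It is generated by the divisors
$$[y]_n=y+\sigma y+\dots+\sigma^{n-1}y,\qquad y\in Y(K_n).$$

\noindent
$\bullet$ $\DD_m$ is the set of the effective elements of $\Div(Y)$ of degree $m$. As $K$ is perfect, this is the set of $K$-points of the $m$-th symmetric power of $Y$. So it is a definable set of rank at most $m$.

\smallskip\noindent
$\bullet$ A \emph{character} of $Y$ is a homomorphism $\psi:\Div(Y)\to\C^\times$ that is simple on each $\DD_m$. Its \emph{characteristic series} is
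$$S_{Y,\psi}(u)=\sum_{m\ge0}a_mu^m,\qquad\text{where}\quad a_m=\int_{\DD_m}\psi\,d\nu_m.$$
We also put
$$c_n(Y,\psi)=\int_{Y(K_n)}\psi([y]_n)\,d\nu_n(y).$$
When $\psi=1$ we write $S_Y$ and $c_n(Y)$. Thus $c_n(Y)=\nu_n(Y(K_n))$.

\begin{lemma}\label{euler}
$S_{Y,\psi}(u)=\exp\big(\sum_{n\ge1}c_n(Y,\psi)\,u^n/n\big)$.
\end{lemma}

\begin{proof}
For each sequence $(m_n)$ with $\sum nm_n=m$, map $\prod_nY(K_n)^{m_n}$ into $\DD_m$ by adding up the divisors $[y]_n$ of the components. The fibres have bounded size. The divisors with a multiple point lie in an algebraic set of dimension at most $m-1$, and so can be disregarded. Any other divisor is in the image of exactly one of these maps, the one for which $m_n$ is its number of $\sigma$-orbits of size $n$. It has $\prod n^{m_n}m_n!$ preimages. So \eqref{push} gives
$$a_m=\sum_{m_1+2m_2+\dots=m}\ \prod_n\frac1{m_n!}\Big(\frac{c_n(Y,\psi)}{n}\Big)^{m_n},$$
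as required.
\end{proof}

A \emph{modulus} for $Y$ is an effective $\sigma$-invariant divisor $\mk$ on $\overline Y$ with support $\overline Y\setminus Y$. For a rational function $f\in K(Y)$, we write $f\equiv1\pmod\mk$ if $f-1$ vanishes at each point of this support at least to the order prescribed by $\mk$. In that case $\dv f\in\Div(Y)$. A homomorphism defined on $\Div(Y)$ \emph{has modulus $\mk$} if it is trivial on all these divisors. Put
$$m_0(Y,\mk)=2g(Y)-1+\deg\mk.$$

\begin{lemma}\label{rr}
Let $\psi$ be a character with modulus $\mk$, and let $m,m'\ge m_0(Y,\mk)$. If $E\in\Div(Y)$ has degree $m'-m$, then $a_{m'}=\psi(E)\,a_m$.
\end{lemma}

\begin{proof}
Put $\pi=g(Y)-1+\deg\mk$. Let $Z$ be the set of all $(D,D')\in\DD_m\times\DD_{m'}$ such that $D'=D+E+\dv f$ for some $f\equiv1\pmod\mk$. This $f$ is unique. So the fibre of $Z$ over $D$ is in bijection with
$$A_D=\{f\in\LL(D+E)\mid f\equiv1\ (\mathrm{mod}\ \mk)\},$$
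where $\LL(\cdot)$ denotes the Riemann--Roch space over $K$. We have $\deg(D+E-\mk)>2g(Y)-2$. Hence $\LL(D+E-\mk)$ has dimension $m'-\pi$, and codimension $\deg\mk$ in $\LL(D+E)$. It follows that $A_D$ is a nonempty affine space of dimension $m'-\pi$.

These spaces can be parametrized uniformly. Let $E^+$ be the positive part of $E$. Choose $N$ such that $\Lambda=\LL(N\mk)$ has dimension greater than $m+\deg E^+$, and fix a basis of $\Lambda$. Reduced echelon forms provide definable base points and bases for any definable family of affine subspaces of $\Lambda$. So we can pick, definably in $D$, a nonzero $h_D\in\LL(N\mk-D-E^+)$. Then $h_DA_D$ is an affine subspace of $\Lambda$. This subspace, and the divisor $D'$ attached to each of its points, are described by conditions on the divisors of elements of $\Lambda$. Hence they are definable uniformly in $D$.

Thus $Z$ is definable, and there is a definable bijection $Z\to\DD_m\times K^{m'-\pi}$ that preserves $D$. By symmetry, there is a definable bijection $Z\to\DD_{m'}\times K^{m-\pi}$ that preserves $D'$. On $Z$ we have $\psi(D')=\psi(E)\psi(D)$. Integrating this identity with respect to $\nu_{m+m'-\pi}$ gives the result.
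\end{proof}

\begin{cor}\label{zeta}
Let $i$ be the least positive degree of an element of $\Div(Y)$. Then $(1-u^i)S_Y(u)$ is a polynomial in $u^i$.

If $Y(K)\neq\emptyset$, then $S_Y$ has at most a simple pole at $u=1$. If there is no pole, then $S_Y$ is a polynomial of degree less than $m_0(Y,\mk)$, for every modulus $\mk$.
\end{cor}

\begin{proof}
The set $\DD_m$ is empty unless $i$ divides $m$. Moreover $a_{m+i}=a_m$ for $m\ge m_0(Y,\mk)$, by Lemma \ref{rr}. If $Y(K)\neq\emptyset$, then $i=1$.
\end{proof}

The characters that we need come from covers. An \emph{abelian cover} with group $H$ is a finite \'etale map of curves $X\to Y=X/H$, where $H$ is a finite abelian group acting freely on $X$ by automorphisms defined over $K$. Note that $X$ is required to be geometrically irreducible.

For $y\in Y(K_n)$ there is a unique $h\in H$ such that $\sigma^nx=hx$ for all $x$ above $y$. Setting $\Fr([y]_n)=h$ defines a homomorphism
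$$\Fr:\Div(Y)\to H.$$
Its value on a divisor in $\DD_m$ can be computed within the fixed field $K_{m!\,|H|}$. So every homomorphism $\lambda:H\to\C^\times$ gives a character $\lambda\circ\Fr$ of $Y$, which we denote simply by $\lambda$. We say that the cover has modulus $\mk$ if $\Fr$ does.

\begin{proposition}\label{poly}
Let $X\to Y$ be an abelian cover with group $H$ and modulus $\mk$, and assume that $X(K)\ne\emptyset$. If $\lambda:H\to\C^\times$ is nontrivial, then $S_{Y,\lambda}$ is a polynomial of degree less than $m_0(Y,\mk)$.
\end{proposition}

\begin{proof}
If $\lambda(\Fr E)\neq1$ for some $E$ of degree $0$, apply Lemma \ref{rr} with $m'=m$.

Otherwise $\lambda\circ\Fr$ is trivial in degree $0$. The image in $Y$ of a point of $X(K)$ is a divisor of degree $1$ with trivial Frobenius. So $\lambda\circ\Fr$ is identically $1$, and $S_{Y,\lambda}=S_Y$. Let $X'=X/\ker\lambda$, a cover of $Y$ of some degree $k>1$. Then $X'(K_n)\to Y(K_n)$ is $k$-to-$1$ for all $n$, whence $S_{X'}=S_Y^k$ by Lemma \ref{euler}. By Corollary \ref{zeta}, $S_{X'}$ has at most a simple pole at $1$. Therefore $S_Y$ has no pole there, and the same corollary concludes the proof.
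\end{proof}

To obtain moduli we use the following theorems of Lang and Rosenlicht (see \cite[Chapter I, Theorems 4 and 1]{se}), which hold over $\Kb$.

\smallskip\noindent
$\bullet$ Every abelian covering of a curve $Y$, with group $H$, is birationally the pull-back of a separable isogeny $\theta:A'\to A$ of commutative algebraic groups, with kernel $H$, along a rational map $\varphi$ from $Y$ to $A$.

\smallskip\noindent
$\bullet$ If $\varphi:Y\to A$ is a morphism from a smooth affine curve to a commutative algebraic group, then there is a modulus $\mk$ for $Y$ such that $\varphi(\dv f)=0$ whenever $f\equiv1\pmod\mk$. Here $\varphi$ is extended additively to divisors.

\begin{lemma}\label{recip}
Let $X\to Y$ be an abelian cover with group $H$. After removing finitely many points from $Y$, together with their preimages, the cover has a modulus over $K_r$ for all sufficiently divisible $r$. Any larger finite set of points may be removed instead.
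\end{lemma}

\begin{proof}
Take $\theta$ and $\varphi$ as above, and remove enough points for $\varphi$ to be a morphism and for the identification with the pull-back to be an isomorphism. We get a morphism $\varphi':X\to A'$ lying over $\varphi$, with $\varphi'(hx)=\varphi'(x)+h$. Take $\mk$ as in the second theorem. All these data, including the points of $H\subseteq A'$, are defined over some finite extension of $K$. Take any field $K_r$ containing it as the new ground field, and call it $K$.

Let $D=[y]_n$, let $x$ lie above $y$, and put $w=\varphi'(x)$ and $w_D=w+\sigma w+\dots+\sigma^{n-1}w$. Then
$$\theta(w_D)=\varphi(D)\qquad\text{and}\qquad\sigma w_D-w_D=\sigma^nw-w=\Fr(D).$$
By additivity, every $D\in\Div(Y)$ has a point $w_D\in A'(\Kb)$ with $\theta(w_D)=\varphi(D)$ and $\sigma w_D-w_D=\Fr(D)$. If $D=\dv f$ with $f\equiv1\pmod\mk$, then $w_D\in\ker\theta=H$. So $w_D$ is fixed by $\sigma$, and $\Fr(D)$ is trivial.
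\end{proof}

\section{Rational points through translates}\label{pts}

We show in this section that all curves have the same characteristic series as the line.

\begin{definition}\label{prep}
A \emph{prepared cover} with group $G$ is a finite \'etale map $t:V\to\PP^1\setminus\Sigma$ with the following properties:
\begin{itemize}
\item $\Sigma$ is a nonempty finite subset of $K=\PP^1(K)\setminus\{\infty\}$;
\item $V$ is a curve, and $t$ is the quotient by a finite group $G$ that acts freely on $V$ by automorphisms defined over $K$;
\item the points of $V$ above $\infty$ are $K$-rational;
\item for every cyclic subgroup $H$ of $G$, the cover $V\to V/H$ has a modulus.
\end{itemize}
\end{definition}

The point of the following lemma is that Proposition \ref{poly} and the Cauchy--Schwarz inequality impose opposite signs on the same numbers.

\begin{lemma}\label{vanish}
Let $t:V\to\PP^1\setminus\Sigma$ be a prepared cover with group $G$. Let $H\le G$ be cyclic, and put $Y=V/H$. Then $c_n(Y,\lambda)=0$ for every nontrivial $\lambda:H\to\C^\times$ and every $n\ge1$.
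\end{lemma}

\begin{proof}
Denote by $t$ also the induced map on $Y$, which has degree $e=[G:H]$. Let $\mk$ be a modulus of $V\to Y$. For $x\in K_n$ put
$$F_n(x)=\sum_{y\in Y(K_n),\ t(y)=x}\lambda(\Fr[y]_n).$$
This is a simple function with $|F_n|\le e$. By \eqref{push} and invariance under definable bijections,
\begin{equation}\label{mean}
\int_{K_n}F_n(x-a)\,d\nu_n(x)=c_n(Y,\lambda)\qquad\text{for all } a\in K.
\end{equation}
For $a,b\in K$ put
$$\kappa_n(a,b)=\int_{K_n}F_n(x-a)\,\overline{F_n(x-b)}\,d\nu_n(x).$$

\begin{claim}
There is $M$ such that $\exp\big(\sum_n\kappa_n(a,b)u^n/n\big)$ is a polynomial of degree at most $M$, whenever $\Sigma+a$ and $\Sigma+b$ are disjoint.
\end{claim}

Consider the fibre products over $\PP^1$
\begin{align*}
V_{ab}&=\{(v,v')\in V\times V\mid t(v)+a=t(v')+b\},\\
Y_{ab}&=\{(y,y')\in Y\times Y\mid t(y)+a=t(y')+b\},
\end{align*}
where $\infty+a=\infty$. Both are finite and \'etale over the complement of $(\Sigma+a)\cup(\Sigma+b)$ in $\PP^1$. The maps $t+a$ and $t+b$ on $V$ define two Galois extensions of $\Kb(x)$ with disjoint sets of branch points. Their intersection is everywhere unramified, hence trivial, so they are linearly disjoint. Therefore $V_{ab}$ is a curve, and $V_{ab}\to Y_{ab}$ is an abelian cover with group $H\times H$. Moreover $V_{ab}$ has $K$-rational points above $\infty$.

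Let $p,p':\overline{Y_{ab}}\to\overline Y$ be the two projections, each of degree $e$. For $D\in\Div(Y_{ab})$ we have
$$\Fr(D)=(\Fr(p_*D),\Fr(p'_*D)),$$
as one checks on the divisors $[(y,y')]_n$. If $f\equiv1\pmod{p^*\mk}$, then the norm of $f$ along $p$ is congruent to $1$ modulo $\mk$, and its divisor is $p_*\dv f$. The same holds for $p'$. So $V_{ab}\to Y_{ab}$ has modulus $p^*\mk+p'^*\mk$, of degree $2e\deg\mk$.

The function field of $Y_{ab}$ is the compositum of two subfields of index $e$ and genus $g(Y)$. So Castelnuovo's inequality \cite[Section 3.11]{st} gives
$$g(Y_{ab})\le2e\,g(Y)+(e-1)^2.$$

Finally, $\mu(h,h')=\lambda(h)\overline{\lambda(h')}$ is a nontrivial homomorphism on $H\times H$, and $\kappa_n(a,b)=c_n(Y_{ab},\mu)$ by \eqref{push}. The claim follows from Lemma \ref{euler} and Proposition \ref{poly}, since our bounds on the genus and on the modulus do not depend on $a,b$.

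\smallskip
As $K$ is infinite, there are $b_1,b_2,\ldots\in K$ such that the sets $\Sigma+b_j$ are pairwise disjoint. We have $|\kappa_n(b_j,b_l)|\le e^2$. By repeated use of Ramsey's theorem and a diagonal argument, we can pass to a subsequence for which all the limits
$$\kappa_n=\lim_{j\to\infty,\ l>j}\kappa_n(b_j,b_l),\qquad n\ge1,$$
exist. Each coefficient of the series in the claim is a fixed polynomial in finitely many of the numbers $\kappa_n(a,b)$. So $\exp(\sum\kappa_nu^n/n)$ is also a polynomial. Write it as $\prod_{j=1}^s(1-\tau_ju)$, with $s\ge0$ and all $\tau_j\neq0$. Then
\begin{equation}\label{minus}
\kappa_n=-\sum_{j=1}^s\tau_j^n\qquad\text{for all } n\ge1.
\end{equation}

On the other hand, $\nu_n(K_n)=1$. Apply the Cauchy--Schwarz inequality to the function $\sum_{j=J+1}^{J+k}F_n(x-b_j)$. By \eqref{mean} we obtain
$$k^2|c_n(Y,\lambda)|^2\le k\,e^2+2\sum_{J<j<l\le J+k}\re\kappa_n(b_j,b_l).$$
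Let $J\to\infty$, then divide by $k^2$ and let $k\to\infty$. This gives
\begin{equation}\label{plus}
|c_n(Y,\lambda)|^2\le\re\kappa_n\qquad\text{for all } n\ge1.
\end{equation}

By Dirichlet's theorem on simultaneous approximation, there is $n\ge1$ such that all the $\tau_j^n$ have positive real part. For this $n$, \eqref{minus} and \eqref{plus} are incompatible unless $s=0$. So all $\kappa_n$ vanish, and \eqref{plus} yields the lemma.
\end{proof}

\begin{lemma}\label{twist}
Let $t:V\to\PP^1\setminus\Sigma$ be a prepared cover with group $G$. Then $c_n(V/H)=1$ for every subgroup $H$ of $G$ and every $n\ge1$.
\end{lemma}

\begin{proof}
For $\gamma\in G$ put
$$V_n(\gamma)=\{v\in V(\Kb)\mid\sigma^nv=\gamma v\}.$$
This is a definable subset of $V(K_{n|G|})$. It is mapped by $t$ into $\PP^1(K_n)$, so it has rank at most $n$. Let $N(\gamma)=\nu_n(V_n(\gamma))$.

For every subgroup $H$, the preimage of $(V/H)(K_n)$ in $V(\Kb)$ is the disjoint union of the sets $V_n(h)$, $h\in H$. Hence
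\begin{equation}\label{aver}
\sum_{h\in H}N(h)=|H|\,c_n(V/H).
\end{equation}
If $H$ is cyclic, then $V_n(h)$ is the preimage of the set of those $y$ for which $\Fr[y]_n=h$. So, by Lemma \ref{vanish},
$$\sum_{h\in H}\lambda(h)N(h)=|H|\,c_n(V/H,\lambda)=0$$
for every nontrivial $\lambda:H\to\C^\times$. It follows that $N$ is constant on every cyclic subgroup, and therefore on $G$. Since $V/G=\PP^1\setminus\Sigma$, the case $H=G$ of \eqref{aver} shows that the constant is $1$. The lemma now follows from \eqref{aver}.
\end{proof}

\begin{theorem}\label{lw}
Let $K$ be an infinite field with a density, and let $C$ be a curve over $K$. Then $S_C(u)=1/(1-u)$. In particular $\nu_1(C(K))=1$.
\end{theorem}

\begin{proof}
Choose a separating element of $\Kb(C)$, and take the Galois closure of the corresponding extension of the rational function field. After removing a large enough nonempty finite set $\Sigma$ from $\PP^1$, we get an \'etale Galois cover $V\to\PP^1\setminus\Sigma$ over $\Kb$, with group $G$, such that some quotient $V/G_0$ is an open subset of $C$. These data are defined over a finite extension of $K$.

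Enlarge $\Sigma$ so that Lemma \ref{recip} applies to $V\to V/H$ for each of the finitely many cyclic subgroups $H$. Then choose the coordinate on $\PP^1$ so that $\infty\notin\Sigma$. For a suitable $r$ the cover is prepared over $K_r$, the inclusion of $V/G_0$ in $C$ is defined over $K_r$, and $C(K_r)\neq\emptyset$. Finite sets have density $0$. So Remark \ref{base} and Lemma \ref{twist} give
$$c_{rn}(C)=1\qquad\text{for all } n\ge1.$$

It remains to return to $K$. Let $i$ be as in Corollary \ref{zeta}. It divides $r$, because $C(K_r)\neq\emptyset$. By that corollary,
$$S_C(u)=\frac{\prod_{j=1}^s(1-\rho_ju)}{1-u^i},$$
where all $\rho_j\neq0$ and $i$ divides $s$. By Lemma \ref{euler}, $c_{rn}(C)=i-\sum_j\rho_j^{rn}$. Hence
$$\sum_{j=1}^s(\rho_j^r)^n=i-1\qquad\text{for all } n\ge1.$$
Distinct nonzero numbers have linearly independent sequences of powers. So all $\rho_j^r$ equal $1$, and $s=i-1$. As $i$ divides $s$, we conclude that $i=1$ and $s=0$.
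\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Only the implication from (3) to (1) is left. Assume \CP. Then $K$ has a density by Proposition \ref{exist}, and it is quasi-finite by Proposition \ref{qf}. The smooth locus of a geometrically irreducible affine plane curve over $K$ is a curve in our sense. By Theorem \ref{lw}, its set of $K$-points has density $1$, and so is infinite. An infinite field over which all geometrically irreducible plane curves have rational points is PAC \cite[Section 11.2]{fj}. Hence $K$ is pseudofinite, by Ax's theorem \cite{ax}.
\end{proof}

Corollary \ref{answers} follows at once, in view of Remark \ref{examples}.

\section{Final remarks and open questions}\label{fin}

For given formulas and given $d,k,l$, the principle \CP\ is a first order sentence, once the parameters are universally quantified. All these sentences are true in finite fields. So Theorem \ref{main} gives an axiomatization that mentions neither field extensions nor varieties.

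\begin{cor}
The theory of finite fields is axiomatized by the axioms for fields together with the scheme \CP.
\end{cor}

In a measurable structure the Fubini axiom extends Theorem \ref{lw} to all dimensions. Thus varieties have the sizes predicted by the Lang--Weil estimates. We multiply pairs by adding the dimensions and multiplying the measures.

\begin{cor}
Let $K$ be an infinite field definable in a measurable structure with measuring function $h$. If $W$ is a geometrically irreducible variety of dimension $d$ over $K$, then $h(W(K))=h(K)^d$.
\end{cor}

\begin{proof}
Write $h(K)=(\delta,\mu)$, and note that $\delta>0$. A set $X$ of rank at most $d$ satisfies $\dim X\le d\delta$. Put $\nu_d(X)=\operatorname{meas}X/\mu^d$ if equality holds, and $\nu_d(X)=0$ otherwise. This is a density, so $h(C(K))=h(K)$ for every curve $C$, by Theorem \ref{lw}.

Let $d\ge1$. By Bertini's theorems \cite[Chapter 10]{fj}, a dense open subset of $W$ is fibred in curves over a dense open subset of the affine space of dimension $d-1$. The parts that have been removed have smaller rank, and the Fubini axiom gives the result.
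\end{proof}

\begin{remark}
Both finite covers and positivity are needed in Theorem \ref{main}. Let $K$ be the algebraic closure of a finite field. A definable bijection preserves the points of every sufficiently large finite subfield. So counting points in these subfields, modulo a fine ultrafilter, gives a notion of size that satisfies \SP, \EP, and the case $k=1$ of \FP. On the other hand, the o-minimal Euler characteristic of $\R$ satisfies \SP\ and \FP, but takes negative values. Neither field is pseudofinite.
\end{remark}

Ultraproducts of finite fields have ordered strong Euler characteristics. So Corollary \ref{answers} answers the question of Kraj\'\i\v cek and Scanlon up to elementary equivalence. Our argument, however, determines only leading terms. If $\chi$ is a strong Euler characteristic with non-negative values in a totally ordered ring, $q=\chi(K)$, and $C$ is a smooth projective geometrically irreducible curve of genus $g$, it shows that $\chi(C(K))/q$ is infinitely close to $1$. We do not know whether the full Weil bound
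$$(\chi(C(K))-q-1)^2\le4g^2q$$
must hold. Nor do we know whether an arbitrary density, with no Fubini property for infinite fibres, gives the value $1$ to all geometrically irreducible varieties of higher dimension.

Finally, we have not settled the conjecture on supersimple fields. Theorem \ref{main} shows that a counterexample to it must violate an instance of \CP.

\end{document}
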